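# Spectral theory of quantum dimer integrable systems for every Newton polygon

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a torus, the cluster solutions of the tetrahedron equation conserve the quantum dimer Hamiltonians of Goncharov and Kenyon. For every Newton polygon, all real Casimirs and every real Planck constant, we prove that these Hamiltonians and their modular duals commute strongly and have an orthonormal basis of joint eigenvectors. Every joint eigenvalue admits a nonzero, exponentially localized common solution of the quantum mirror curve and its modular dual. Closed sequences of spider moves that preserve the Casimirs have pure point spectrum. The main tool is an explicit trace-class transfer operator, defined for every minimal graph.

## 1. Introduction

### 1.1 The problem and previous results

Sun and Yagi [SY] solve the tetrahedron equation by products of the mutation operators of [FG]. They use these solutions to define three-dimensional lattice models, and they argue for integrability by taking formal traces. The next problem is to diagonalize such systems. On a torus the mutations are spider moves of a bipartite graph, and the conserved quantities are the Hamiltonians of Goncharov and Kenyon [GK]; see [GSZ, IKTY] for the link between dimers and the tetrahedron equation. There is one such system for each convex lattice polygon. Problem 1 of [GK] asks for its spectral decomposition.

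To my knowledge, the best previous results are the following.

- **All polygons.** The Hamiltonians commute in the quantum torus algebra [GK]. They are described there as commuting self-adjoint operators, by appeal to the \*-representation of [FG] on a dense subspace. This does not by itself give commuting spectral projections. Commutativity of three-dimensional transfer matrices is likewise obtained algebraically [IKTY, BKMS].
- **One interior point.** There is a single Hamiltonian. Discreteness of its spectrum is proved for the basic examples in [KM, LST].
- **Chains with 2×2 Lax matrices.** Baxter equations are known for the closed q-Toda and lattice sinh-Gordon chains [KLS, BT, BKP]. For open chains, Baxter operators are built from mutations in [SS, JKL].
- **Conjectures.** For general polygons, [FHM] conjecture quantization conditions which presuppose a discrete joint spectrum. In [MZ] it is argued that these conditions come from suitably decaying solutions of the quantum mirror curve.

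### 1.2 Results

Fix $b>0$ and put $\eta=b+b^{-1}$. Let $\Gamma$ be a finite bipartite graph embedded in an oriented torus, with a reference perfect matching $M_*$. "Matching" will always mean perfect matching.

Orient the edges from white to black and regard matchings as 1-chains. Let $V$ be their real span and $P$ their convex hull. For $m\in V$, the sum of $m_e$ over the edges at a vertex is independent of the vertex; call it the *weight* $|m|$. Let $[m]\in\mathbb R^2$ be the homology class of $m-|m|M_*$. The Newton polygon is $\Delta=[P]$, and $\Delta^\circ$ is its interior.

A difference of two matchings is a sum of disjoint oriented simple loops. Let $\operatorname{rot}$ count counterclockwise contractible loops minus clockwise ones. By Lemma 2 below,
$$\omega(M,M')=\operatorname{rot}(M-M')$$
extends to a skew form on $V$. Vectors in its kernel are called *central*.

A *Weyl system* is a family of operators $W(m)=e^{2\pi x(m)}$, $m\in V_{\mathbb C}$, with
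$$W(m)W(m')=e^{i\pi\omega(m,m')}W(m+m').$$
It is determined by the strongly continuous unitaries $W(iv)$, $v\in V$. For real $v$, the operator $W(v)$ is positive and self-adjoint. The irreducible systems are $e^{2\pi\chi(m)}W_0(m)$, where $\chi\in V^*$ is real and $W_0$ is the Schrödinger representation of $V/\ker\omega$. In these, central vectors act by scalars, the Casimirs.

For $a\in\Delta\cap\mathbb Z^2$, let $H_a$ be the self-adjoint operator of the closed form
$$h_a(\psi)=\sum_{[M]=a}\|W(bM/2)\psi\|^2 .$$
Thus $H_a$ is the form sum $\sum_{[M]=a}W(bM)$. Its *modular dual* $H_a^\vee$ is obtained by replacing $b$ with $1/b$. For minimal graphs, these $H_a$ are the Hamiltonians of [GK] at $q=e^{i\pi b^2}$, up to a scalar and the orientation convention.

**Theorem 1.** *For every $\Gamma$, every $b>0$ and every irreducible Weyl system, all the operators $H_a$ and $H_a^\vee$ have mutually commuting spectral projections.*

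Algebraic commutativity cannot give this. If $\omega(v,v')=1$, then $W(bv)$ and $W(v'/b)$ commute on a common invariant core, although their logarithms are canonically conjugate.

On $L^2(\mathbb R)$, with $[\hat x,\hat p]=i/2\pi$, put $X(\xi)=e^{2\pi(\xi_1\hat x+\xi_2\hat p)}$. This is the Weyl system of the form $\xi\wedge\xi'=\xi_1\xi_2'-\xi_2\xi_1'$. Put $\sigma(a)=(-1)^{a_1+a_2+a_1a_2}$.

**Theorem 2.** *Let $\Gamma$ be minimal, and suppose $\Delta$ has $g\ge1$ interior lattice points. Choose $M_*$ so that $0\in\Delta^\circ$. Fix any $b>0$ and any irreducible Weyl system.*

1. *Each $H_a$ with $a\in\Delta^\circ$ has compact resolvent. The Hilbert space $L^2(\mathbb R^g)$ has an orthonormal basis of joint eigenvectors of all the $H_a$ and $H_a^\vee$.*
2. *For every joint eigenvalue $(E_a,E_a^\vee)_a$ there is a nonzero $Q\in L^2(\mathbb R)$, lying in the domain of $X(v)$ for every $v\in\frac\eta2\Delta^\circ$, such that in the sense of forms*
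$$\sum_{a}\sigma(a)E_a\,X(ba)\,Q=0,\qquad \sum_{a}\sigma(a)E_a^\vee\,X(a/b)\,Q=0 .$$
3. *The quantum dilogarithm of a spider move conjugates the operators $H_a,H_a^\vee$ of one graph into those of the other. A sequence of spider moves that returns to $\Gamma$ up to isotopy and preserves the Casimirs acts by a unitary with pure point spectrum, diagonal in a joint eigenbasis.*

The proofs use the transfer operator $T(\xi)$ of §4, which has one double sine factor per edge and two spectral parameters. For the graphs of the cubic lattice with helical boundary conditions, we also prove that the $T(\xi)$ form a commuting family of trace-class operators (§5).

I do not prove the converse of Theorem 2(2), simplicity of the joint spectrum, or the topological string formula of [FHM].

Three ideas are adapted from elsewhere: controlling unbounded Hamiltonians by commuting compact operators [EFK], factorizing a three-dimensional transfer matrix [Ba, BKMS], and the null vector of the isoradial Kasteleyn matrix [Ke].

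## 2. Standard facts

**Entire vectors.** Inner products are linear in the second slot. Let $\mathcal D$ be the space of vectors $\phi$ for which $v\mapsto W(iv)\phi$ extends to an entire function. All $W(m)$ preserve $\mathcal D$ and satisfy the Weyl relation there. For real $v,t$ we have $W(v+it)=W(v/2)W(it)W(v/2)$, so
$$|\langle\phi,W(v+it)\psi\rangle|\le\|W(v/2)\phi\|\,\|W(v/2)\psi\|\qquad(\phi,\psi\in\mathcal D).\tag{1}$$

**Lemma 1.** *For $v_1,\dots,v_k\in V$, the space $\mathcal D$ is dense in $\bigcap_j\operatorname{Dom}W(v_j)$ for the sum of the graph norms.*

*Proof.* Put $\psi_n=\int\rho_n(v)W(iv)\psi\,dv$, where $\rho_n$ is a Gaussian approximate identity on $V$. Then $\psi_n\in\mathcal D$ and $\psi_n\to\psi$. Moreover
$$W(v_j)\psi_n=\int\rho_n(v)e^{-2\pi\omega(v_j,v)}W(iv)W(v_j)\psi\,dv\longrightarrow W(v_j)\psi.\qquad\square$$

**The double sine function.** The function $S=S_b$ is meromorphic, real on $\mathbb R$, and invariant under $b\to1/b$. It is holomorphic and nonzero for $0<\operatorname{Re}z<\eta$. It satisfies
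$$S(z+b)=2\sin(\pi bz)S(z),\qquad S(z)S(\eta-z)=1,\qquad \lim_{z\to0}2\pi zS(z)=1 .$$
With a real constant $c_b$, uniformly for bounded $\operatorname{Re}z$,
$$S(\eta/2+z)\sim e^{\mp\frac{i\pi}2(z^2+c_b)}\qquad(\operatorname{Im}z\to\pm\infty).\tag{2}$$
Hence, for $0<\operatorname{Re}z<\eta$,
$$|S(z)|\le C(1+|z|^{-1})\min(1,|\eta-z|)\,e^{-\pi|\operatorname{Im}z|(\eta/2-\operatorname{Re}z)}.\tag{3}$$
We use the integral form of the pentagon identity ([FKV]; see also [SY, §5]):
$$S(\alpha)\,S\big(\tfrac{\eta-\alpha}2+v\big)\,S\big(\tfrac{\eta-\alpha}2-v\big)=\int_{\mathbb R}S\big(\tfrac\alpha2+i\tau\big)S\big(\tfrac\alpha2-i\tau\big)e^{2\pi\tau v}\,d\tau.\tag{4}$$
It holds when the three arguments on the left have positive real parts.

**Minimal graphs.** A graph with disc faces and no univalent vertices is *minimal* if its zigzag strands, lifted to the plane, have no closed loops, self-crossings or parallel bigons. Every convex lattice polygon comes from a minimal graph. Such graphs have the following properties ([GK, §§2–3], [Gu, §3], [Br, Ch. 4]).

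- **(F1)** Each vertex of $\Delta$ is the class of exactly one matching, called a *corner matching*.
- **(F2)** Each edge lies in some corner matching.
- **(F3)** Let $M_0,M_1$ be the corner matchings, suitably ordered, at the ends of a side of lattice length $n$. Then $M_1-M_0=Z_1+\dots+Z_n$, where the $Z_j$ are disjoint homologous zigzag loops. The matchings on this side are the $M_0+\sum_{j\in J}Z_j$.
- **(F4)** The form $\omega$ has rank $2g$.

By (F2) and the Birkhoff–von Neumann theorem, $V$ then consists of all chains with constant vertex sums.

## 3. Two lemmas on dimers

Inserting pairs of bivalent vertices changes none of the objects above. So we may assume that the edges are straight for a flat metric on the torus.

For distinct edges $e,f$ at a vertex $v$, let $\angle(e,f)\in(0,2\pi)$ be the counterclockwise angle from $e$ to $f$. Put
$$\omega_v(e,f)=\frac12-\frac{\angle(e,f)}{2\pi},$$
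and let $\omega_v$ vanish on all other pairs of edges. Let $\omega_\circ$ and $\omega_\bullet$ be the sums of these skew forms over the white and the black vertices. Put $\iota=\omega_\circ+\omega_\bullet$. For $m\in V$ and a real cycle $t$, put
$$D(m,t)=\sum_e|t_e|\,\big(|m|/2-m_e\big).$$

**Lemma 2.**

1. *On $V$ we have $\omega=\omega_\circ-\omega_\bullet$. For cycles in $V$ we have $\iota(t,t')=[t]\wedge[t']$.*
2. *For $m,m'\in P$ and a real cycle $t$, both $|\omega(m-m',t)|$ and $|[m-m']\wedge[t]|$ are at most $D(m,t)+D(m',t)$.*
3. *If $\Gamma$ is minimal and $m\in V$ has positive entries, then $D(m,t)\ge c\|t\|$ for some $c>0$, locally uniformly in $m$.*

*Proof.* Let $t$ be a simple loop. Suppose it arrives at $v$ along $e$ and leaves along $f$, turning by the angle $2\pi\kappa_v=\angle(e,f)-\pi$. Near $v$ we have $t=\pm(f-e)$, with the plus sign when $v$ is white. For a matching $M$, the definition gives
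$$\omega_v(M,f-e)=-\kappa_v+\varepsilon_v.\tag{5}$$
Here $\varepsilon_v$ is $0$, $\frac12$ or $-\frac12$ according as the $M$-edge at $v$ lies on $t$, to its right, or to its left. Since $\sum\kappa_v=\operatorname{rot}t$,
$$(\omega_\circ-\omega_\bullet)(M,t)=-\operatorname{rot}t+\sum_v\varepsilon_v.\tag{6}$$
Applying this to the loops of $M'-M$ proves the first identity.

For a difference $M-M'$ the turning terms cancel:
$$\omega(M-M',t)=\sum_v(\varepsilon_v-\varepsilon'_v),\qquad\iota(M-M',t)=\sum_v\pm(\varepsilon_v-\varepsilon'_v).$$
The second sum is the average of the fluxes of $M-M'$ through the two push-offs of $t$. So it equals $[M-M']\wedge[t]$, which proves part 1.

For a simple loop, $2D(m,t)$ is the sum, over the vertices of $t$, of the entries of $m$ on the incident edges not in $t$. In particular $D(M,t)=\sum|\varepsilon_v|$. This proves parts 2 and 3 for simple loops. Every real cycle $t$ is a positive combination of simple loops whose signs agree with those of $t$, and $D$ is additive over such a combination. $\square$

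Part 1 identifies $\omega$ on cycles with the pairing of [GK], which is the intersection form with the cyclic orders reversed at the vertices of one colour.

**Lemma 3.** *If $\theta\in V_{\mathbb C}$ and $|\theta|=1$, then*
$$\sum_M\sigma([M])\,e^{-i\pi[M]\wedge[\theta]-i\pi\omega(M,\theta)}\prod_{e\in M}\sin\pi\theta_e=0 .$$

*Proof.* At a white vertex $w$, list the edges $e_1,\dots,e_d$ by increasing direction $2\pi\nu_e\in[0,2\pi)$. Put $\varphi_j=\theta_{e_1}+\dots+\theta_{e_j}$ and give $e=e_j$ the weight
$$K_e=e^{2\pi i\varphi_j}-e^{2\pi i\varphi_{j-1}}.$$
Since $\varphi_d=1$, every row of the white-by-black matrix $K$ sums to zero. Hence $\det K=0$.

By definition, $\omega_w(e_j,\theta)=\nu_{e_j}-\frac12(\varphi_j+\varphi_{j-1})$ plus a constant depending only on $w$. So $K_e=c_w\sin(\pi\theta_e)\,e^{2\pi i(\nu_e-\omega_w(e,\theta))}$ with $c_w\ne0$. Since $2\omega_\circ=\omega+\iota$, expanding the determinant gives
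$$\sum_M\operatorname{sgn}(M)\,e^{2\pi i\nu(M)}e^{-i\pi(\omega+\iota)(M,\theta)}\prod_{e\in M}\sin\pi\theta_e=0 .$$
By Lemma 2, $\iota(M,\theta)=[M]\wedge[\theta]+\iota(M,M_*)+\iota(M_*,\theta)$. It remains to show that $\operatorname{sgn}(M)e^{2\pi i\nu(M)-i\pi\iota(M,M_*)}$ is a constant multiple of $\sigma([M])$.

Relative to $M_*$, this factor is a product over the loops $t$ of $M-M_*$. Suppose $t$ has $2k$ edges, and let $\kappa_\circ,\kappa_\bullet$ be the sums of $\kappa_v$ over its white and black vertices. By (5), $t$ contributes
$$(-1)^{k-1}\cdot(-1)^ke^{2\pi i\kappa_\circ}\cdot e^{-i\pi(\kappa_\circ-\kappa_\bullet)}=-(-1)^{\operatorname{rot}t}=\sigma([t]).$$
The last equality holds because $\sigma=-1$ on primitive classes. Finally, $\sigma$ is multiplicative on the classes of disjoint loops. $\square$

## 4. The transfer operator

In this section $\Gamma$ is minimal and $W$ is irreducible.

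Corner matchings are central. Indeed, flipping a contractible alternating loop would contradict (F1). Simple zigzag loops are central by (6): the white and black vertices matched off such a loop are equally many, and their matching edges lie on opposite sides. By (F3), $H_a$ is therefore a scalar for $a\in\partial\Delta$.

Let $V_0=\{t\in V:|t|=0,\ [t]=0\}$. The corner matchings and $V_0$ together span $V$. Call a real chain *positive* if all its entries are positive. Put
$$\Omega=\eta\Delta^\circ+i\mathbb R^2,\qquad F(s)=\prod_eS(s_e).$$
For $\xi\in\Omega$, choose a central $s\in V_{\mathbb C}$ with $|s|=\eta$, $[s]=\xi$ and $\operatorname{Re}s$ positive. By (F2), a suitable combination of corner matchings will do. Define
$$\boxed{\,T(\xi)=\int_{V_0}F(s+it)\,W(-s-it)\,dt\,}$$

By (3), for real positive $m$ of weight $\eta$ and any real cycle $t$,
$$|F(m+it)|\le Ce^{-\pi D(m,t)}.\tag{7}$$
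Since $W(-s)$ is a scalar, Lemma 2(3) shows that the integral converges absolutely.

By (1), (7) and Cauchy's theorem, a matrix element of $T(\xi)$ between entire vectors can be computed with *any* $s$ of weight $\eta$ and class $\xi$ whose real part is positive. In particular $T(\xi)$ is independent of the choice of $s$. It is holomorphic in $\xi$ and invariant under $b\to1/b$.

**Proposition 4.**

1. *$T(\xi)$ is of trace class, and $T(\xi)^*=T(\bar\xi)$.*
2. *For $\xi\in b^{-1}\Delta^\circ+i\mathbb R^2$, the range of $T(\xi+ba)$ lies in $\operatorname{Dom}h_a$.*
3. *For such $\xi$, every $\phi\in\mathcal D$ and every $\psi$,*
$$\sum_a\sigma(a)e^{-i\pi b\,a\wedge\xi}\,\langle H_a\phi,T(\xi+ba)\psi\rangle=0.\tag{8}$$

*The same statements hold with $1/b$ and $H_a^\vee$.*

*Proof.* (1) By (7) and Cauchy's estimates, $t\mapsto F(s+it)$ is a Schwartz function. Integrate first over the central directions in $V_0$. This exhibits $T(\xi)$ as the Weyl transform of a Schwartz function on $V/\ker\omega$, which is of trace class. The formula for the adjoint is immediate.

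For the other parts, choose a central $s_0$ of weight $1/b$ and class $\xi$ with positive real part. First take $\phi,\psi\in\mathcal D$.

(2) Let $[M]=a$, and let $\theta\in P$ be a convex combination of corner matchings with $[\theta]=a$. Compute $\langle W(bM/2)\phi,T(\xi+ba)\psi\rangle$ using $s=s_0+\frac b2(M+\theta)$. The operator $W(bM/2)W(-s-it)$ is $e^{\pi b\,\omega(M-\theta,t)/2}$ times a constant times a unitary. By (7) and Lemma 2(2), the integrand is at most
$$Ce^{-\pi D(\operatorname{Re}s_0,\,t)}\|\phi\|\,\|\psi\|.$$
So the matrix element is at most $C'\|\phi\|\|\psi\|$, and this bound extends to all $\psi$. Since $\mathcal D$ is a core for $W(bM/2)$, the claim follows.

(3) Compute $\langle W(bM)\phi,T(\xi+b[M])\psi\rangle$ using $s=s_0+bM$. With $z=s_0+it$, it equals
$$\int_{V_0}F(z)\,e^{-i\pi b\,\omega(M,z)}\prod_{e\in M}2\sin(\pi bz_e)\ \langle\phi,W(-z)\psi\rangle\,dt .$$
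Sum over $M$ with the coefficients in (8). The integrand vanishes by Lemma 3 with $\theta=bz$. The identity extends to all $\psi$ by continuity. $\square$

The next lemma will show that $T$ does not annihilate eigenvectors.

**Lemma 5.** *In the notation of (F3), assume $W(Z_1)=\dots=W(Z_n)$. Let $\mu$ lie in the open segment from $M_0$ to $M_1$, and let $\theta\in P$ be positive and central. Put $s_u=(\eta-u)\mu+u\theta$. Then, as $u\downarrow0$, the operator $u^{2n-1}T([s_u])$ converges strongly to a nonzero multiple of the identity.*

*Proof.* **The networks.** Call an edge *common* if it lies in both $M_0$ and $M_1$, and *free* if it lies in neither. The loops $Z_j$ cut the torus into $n$ annuli. In each annulus, contract the common edges to nodes and orient the free edges from white to black. Because the $Z_j$ are zigzags, one boundary loop acts as a source and the other as a sink. The resulting network has no directed cycle: flipping one in $M_0$ would give a matching on this side of $\Delta$ containing a free edge, contrary to (F3).

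Each $m\in V$ restricts to a flow on each network, and the $n$ flows have a common value $k(m)$. For a cycle $m$, this value is its intersection number with $Z_1$, up to sign. Restriction therefore maps $V_0$ onto the flows of value zero, with kernel $\{\sum\tau_jZ_j:\sum\tau_j=0\}$. Choose a complement $V_1$ to this kernel. Its dimension is $\#\mathrm{free}-\#\mathrm{common}-n$.

**The pointwise limit.** Substitute
$$t=ut'+u^{-1}\sum_j\tau_jZ_j,\qquad t'\in V_1,\quad \sum_j\tau_j=0 .$$
On the free edges, $z_e=\theta_e+it'_e$ is a flow of value $k=k(\theta)>0$. For a common edge $e$, let $z_e^*$ be the flow through the corresponding node. The arguments of $S$ are:

- $uz_e$ on a free edge;
- $\eta-uz_e^*$ on a common edge;
- $\eta/2\pm(\delta_u+i\tau_j/u)+uy_e$ on $Z_j$, with alternating signs.

In the last case $\delta_u$ is real and converges to a point of $(-\eta/2,\eta/2)$, and $y_e=\theta_e-\frac12+it'_e$. Summing over the white vertices of $Z_j$ gives $\sum_{e\in Z_j}y_e=-k$.

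By (2), the product of the factors on $Z_j$ tends to $e^{-\pi k|\tau_j|}$ when $\tau_j\ne0$. When $\tau_j=0$, the same follows from $S(z)S(\eta-z)=1$. The other factors and the Jacobian contribute the power $u^{1-2n}$. So the rescaled scalar integrand tends to a nonzero constant times
$$R(t')\,e^{-\pi k\sum|\tau_j|},\qquad R(t')=\prod_{\rm common}z_e^*\Big/\prod_{\rm free}z_e .$$
By the hypothesis on the $W(Z_j)$, the operator factor is $W(-s_u)W(-iut')$. It is uniformly bounded and tends strongly to the nonzero scalar $W(-\eta\mu)$.

**Domination.** A simple loop $t$ with $D(\mu,t)=0$ alternates for both $M_0$ and $M_1$. Since the networks are acyclic, it is $\pm Z_j$. Together with Lemma 2(3), this gives
$$D(s_u,t)=(\eta-u)D(\mu,t)+uD(\theta,t)\ge c\,(u\|t'\|+\|\tau\|).$$
The factor $e^{-\pi cu\|t'\|}$ absorbs the factors $1+u|z_e|$ coming from (3). So the rescaled integrand is at most $C|R(t')|e^{-c\|\tau\|}$.

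**The integral of $R$.** It remains to show that $R$ is integrable with nonzero integral. Up to the constant $k^{-n}$, it is the product of the factors $(z_1+\dots+z_d)/(z_1\cdots z_d)$ over the sources and inner nodes, where $z_1,\dots,z_d$ are the outgoing flows. Split off one outgoing edge at a time. Then $R$ becomes a product of kernels $1/z'+1/z''$, where $z'+z''=z$ is determined by the earlier splittings in a topological order. All real parts are fixed and positive, and the $\operatorname{Im}z'$ are linear coordinates on $V_1$. For fixed $z$,
$$\int\Big(\frac1{z'}+\frac1{z''}\Big)\,d\operatorname{Im}z'=2\pi,$$
$$\int\Big|\frac1{z'}+\frac1{z''}\Big|\log^p(2+|z'|+|z''|)\,d\operatorname{Im}z'\le C_p\log^{p+1}(2+|z|).$$
Integrating in reverse order proves both claims. Dominated convergence finishes the proof. $\square$

## 5. Helical honeycombs

Let $\zeta=e^{2\pi i/3}$. Take the honeycomb whose black vertices are $\mathbb Z[\zeta]$ and whose white vertices are the centres of the triangles $\{z-\zeta,z+1,z\}$. For $1\le r<N$, let $\Gamma_{N,r}$ be its quotient by the kernel of the additive map
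$$\mathbb Z[\zeta]\to\mathbb Z/N,\qquad1\mapsto1,\quad\zeta\mapsto r .$$
White vertex $i$ is joined to the black vertices $i-r,\ i+1,\ i$ by edges $A_i,B_i,C_i$, in counterclockwise order.

This graph is minimal. Its corner matchings are the three parallel classes $A,B,C$. The difference $B-C$ is a single loop, so the triangle $\Delta$ has a primitive side from $[B]$ to $[C]$. We call this side the *base*.

**Proposition 6.** *For $\Gamma_{N,r}$ and any irreducible Weyl system, the operators $T(\xi)$ commute. They have an orthonormal basis of joint eigenvectors, each of which is an eigenvector of every $H_a$ and every $H_a^\vee$.*

*Proof.* **Step 1: coordinates.** Put $(L\alpha)_i=\alpha_{i+1}+\dots+\alpha_{i+r}$ and $Y=L+\frac12$. Identify $\alpha\in\mathbb C^N$ with the cycle whose entries on $A_i,B_i,C_i$ are
$$\alpha_i,\qquad(L\alpha)_i,\qquad-\alpha_i-(L\alpha)_i .$$
At the black end of $A_i$, the three entries are the same with $L$ replaced by $L^{\mathsf T}$.

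On cycles, each $\omega_v$ equals $\frac12(t_At'_B-t_Bt'_A)$, in terms of the $A$- and $B$-entries at $v$. Hence
$$\omega(\alpha,\alpha')=\alpha\cdot(Y-Y^{\mathsf T})\alpha'.$$
The vector $\mathbf 1=(1,\dots,1)$ is central, and $V_0=\{\sum\alpha_i=0\}$. A general chain of weight $\eta$ is
$$s=\alpha+(\eta/2+y)B+(\eta/2-y)C .$$
The numbers $u=\sum\alpha_i$ and $y$ are affine coordinates for $\xi=[s]$.

**Step 2: two factorizations.** For $0<\operatorname{Re}z<N\eta/2$ define
$$Q_\pm(z)=\int_{\beta\in\frac zN\mathbf 1+iV_0}\ \prod_iS(\beta_i)\;e^{\mp i\pi\beta\cdot Y\beta}\,W(-\beta)\,d\operatorname{Im}\beta .$$
Since $Y$ is circulant, the Gaussian has constant modulus on the contour. By (3), $Q_\pm(z)$ is bounded and holomorphic in $z$. Also $Q_+(z)^*=Q_-(\bar z)$.

Group the factors of $F(s)$ by white vertices. The three factors at vertex $i$ form the left side of (4), with $\alpha=\alpha_i$ and $v=y+(Y\alpha)_i$. Apply (4) at every vertex, and put $\beta=\alpha/2+i\tau$ and $\gamma=\alpha/2-i\tau$. Then
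$$e^{2\pi\tau\cdot Y\alpha}\,W(-\alpha)=e^{i\pi\gamma\cdot Y\gamma}\,W(-\gamma)\;e^{-i\pi\beta\cdot Y\beta}\,W(-\beta).$$
Take $y$ on the line $\operatorname{Re}\big(y+(r+\frac12)u/N\big)=0$. On the contour $\alpha\in\frac uN\mathbf 1+iV_0$ every $v$ is then imaginary, so the multiple integral converges absolutely. With $\rho=\sum\tau_i$ and a scalar $c(y)\ne0$, we obtain
$$T(\xi)=c(y)\int_{\mathbb R}e^{2\pi y\rho}\,Q_-(u/2-i\rho)\,Q_+(u/2+i\rho)\,d\rho.\tag{9}$$

Now group the factors by black vertices instead. This replaces $Y$ by $Y^{\mathsf T}$. The two Gaussians are unchanged, and the order of $W(-\gamma)$ and $W(-\beta)$ is reversed. So (9) also holds with the two operators in the opposite order.

By uniqueness of the Fourier transform in $\operatorname{Im}y$, the operator $Q_+(z)$ commutes with $Q_+(z')^*$ whenever $\operatorname{Re}z=\operatorname{Re}z'$. In particular $Q_+(z')$ is normal. By Fuglede's theorem, $Q_+(z)$ also commutes with $Q_+(z')$. By holomorphy all the $Q_\pm(z)$ commute. By (9) and holomorphy in $y$, so do all the $T(\xi)$.

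**Step 3: eigenvectors.** The $T(\xi)$ are commuting compact normal operators, so they have an orthonormal basis of joint eigenvectors. Let $\psi$ be one, with $T(\xi)\psi=f(\xi)\psi$. The function $f$ is holomorphic on $\Omega$. Lemma 5 applies to the base, where $n=1$, and gives
$$|f([s_u])|\to\infty\qquad(u\downarrow0)\tag{10}$$
for every $\mu$ strictly between $B$ and $C$.

Let $\phi\in\mathcal D$ be orthogonal to $\psi$. We claim that the set $I=\{a:\langle H_a\phi,\psi\rangle\ne0\}$ is empty. It lies in $\Delta^\circ$, because the boundary $H_a$ are scalars. By (8) and analytic continuation,
$$\sum_{a\in I}\sigma(a)\,\langle H_a\phi,\psi\rangle\,e^{-i\pi b\,a\wedge\xi}f(\xi+ba)=0\tag{11}$$
on the convex tube $\{\xi:\xi+bI\subset\Omega\}$.

Suppose $I$ is nonempty. Since the base is primitive, the interior lattice points have distinct heights above it. Let $a_0$ be the lowest point of $I$. Write $a_0=(1-h)[\mu]+h[A]$, with $\mu$ strictly between $B$ and $C$. For every other $a\in I$, the point
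$$[\mu]+a-a_0=a+h([\mu]-[A])$$
has positive barycentric coordinates. Therefore $\eta[\mu]+b(a-a_0)\in\eta\Delta^\circ$.

Put $\xi=[s_u]-ba_0$ in (11) and let $u\downarrow0$. The term $a_0$ is unbounded by (10), while all the other terms converge. This contradiction proves the claim.

The claim says that $\langle\psi,H_a\phi\rangle=E_a\langle\psi,\phi\rangle$ for all $\phi\in\mathcal D$, with constants $E_a$. Since $f\not\equiv0$, Proposition 4(2) gives $\psi\in\operatorname{Dom}h_a$. By Lemma 1, $\mathcal D$ is a form core. Hence $\psi\in\operatorname{Dom}H_a$ and $\psi$ is an eigenvector of $H_a$. The same argument applies to $H_a^\vee$. $\square$

**Remark.** The operator $Q_+$ has the form of a layer transfer matrix on the cubic lattice. Put a canonical pair at each site, and represent $W(\beta)$ by $e^{2\pi(\beta\cdot\hat x+\beta'\cdot\hat p)}$ with $\beta'=L\beta$. The integrand of $Q_+$ becomes the product of the one-site operators
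$$S(\beta_i)\,e^{-i\pi\beta_i^2/2}\,e^{-2\pi\beta_i'\hat p_i}\,e^{-2\pi\beta_i\hat x_i}.$$
The variables obey the conservation law $\beta_i+\beta'_i=\beta_{i+r}+\beta'_{i-1}$ of a helical square lattice. There is one dilogarithm per site, as for a single copy of the triangle-quiver mutation in [SY].

## 6. Proof of Theorem 1

We show that every graph is a degeneration of a helical honeycomb.

Take $N=r^2+r+1$ with $r\equiv1\pmod3$, and write $\Gamma'=\Gamma_{N,r}$. Its period lattice is the ideal $(\zeta-r)$. After a rotation and rescaling, $\Gamma'$ is a honeycomb of mesh $O(1/r)$ on the fixed torus $\mathbb C/\mathbb Z[\zeta]$. Draw $\Gamma$ on the same torus.

Since $\zeta-1$ divides $\zeta-r$, the faces of $\Gamma'$ have a proper colouring by $0,1,2$. The edges between colours $1$ and $2$ form a matching $M'$. We use it as the reference matching of $\Gamma'$.

**Lemma 7.** *For large $r$ there are a subgraph $G\subset\Gamma'$ and a linear injection $V(\Gamma)\to V(\Gamma')$, $m\mapsto\tilde m$, which preserves weight, class and $\omega$. It maps the matchings of $\Gamma$ bijectively onto the matchings of $\Gamma'$ that agree with $M'$ outside $G$.*

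*Proof.* In both graphs, direct the edges of the reference matching from black to white, and all other edges from white to black. The matchings are then the reference matching plus sums of disjoint directed loops.

In $\Gamma'$ the faces of colours $1$ and $2$ are directed hexagons, and every edge lies on one of them. So any curve can be followed, within distance $O(1/r)$, by a directed path.

Choose small disjoint discs about the vertices of $\Gamma$. Choose thin tubes along its edges, meeting each other only inside the discs of common endpoints. For each vertex $v$, choose a nearest vertex $v'$ of $\Gamma'$.

First replace each edge $v\to w$ of $M_*$ by a simple directed path from $v'$ to $w'$ that follows its tube. Then treat the other edges $w\to v$ one at a time. Take a simple directed path from $w'$ to $v'$ following the tube. Keep only the part from its last contact with earlier paths in the disc of $w$ to its next contact, which is in the disc of $v$. Let $G$ be the union of all these paths.

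Near a black vertex of $\Gamma$ the paths only merge. They form a tree directed towards a root on the outgoing $M_*$-path. Near a white vertex they only branch, and form a tree directed away from a root on the incoming $M_*$-path. Contracting these trees gives $\Gamma$.

Therefore cycles of $\Gamma$ lift uniquely to $G$. Disjoint simple loops lift to disjoint simple loops isotopic to them, and directed loops lift to directed loops. Conversely, a directed loop of $G$ that meets one of the trees passes through its root. So disjoint directed loops of $G$ project to disjoint directed loops of $\Gamma$.

Put $\tilde m=|m|M'+\operatorname{lift}(m-|m|M_*)$. Isotopy preserves homology classes and $\operatorname{rot}$, so this map has the stated properties. $\square$

Now let $e^{2\pi\chi}W_0$ be the given Weyl system of $\Gamma$. Extend $\chi$ to $V(\Gamma')$, and let $W'$ be the corresponding irreducible system of $\Gamma'$.

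Let $d(M)\ge0$ be the number of edges outside $G$ on which $M$ differs from $M'$. This extends to a linear function on $V(\Gamma')$. Apply Proposition 6 to the systems $e^{-2\pi nd}W'$, $n=1,2,\dots$. Their forms are
$$\sum_{[M]=a}e^{-2\pi bn\,d(M)}\|W'(bM/2)\psi\|^2 .$$
As $n\to\infty$, they decrease to the sum over the matchings with $d(M)=0$. By Lemmas 1 and 7, this limit is closable, and its closure is the form $h_a$ of $\Gamma$ in the Weyl system $m\mapsto W'(\tilde m)$. By the monotone convergence theorem for forms [Ka, Theorem VIII.3.11], the resolvents converge strongly. The same holds for the dual forms. Strong limits of commuting, uniformly bounded operators commute. So the conclusion of Theorem 1 holds for the system $m\mapsto W'(\tilde m)$.

This system may be reducible. In Darboux coordinates adapted to the image of $V(\Gamma)$, it is a multiple of the direct integral of the systems $e^{2\pi(\chi+\ell_y)}W_0$ over $y\in\mathbb R^k$. Here $\ell_y\in V(\Gamma)^*$ depends linearly on $y$. So the resolvents commute for almost every $y$.

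The resolvents are norm-continuous in $y$, because changing $y$ only rescales the finitely many terms of each form. Hence they commute at $y=0$. $\square$

## 7. Proof of Theorem 2

### Part 1: discreteness

Let $a$ be an interior lattice point. We first show that every $m\in P$ of class $a$ is an average of matchings of class $a$. Write $m=m_0+\partial h$, where $m_0$ is an integer chain of weight $1$ and class $a$, and $h$ is a real function on the faces. For $y\in[0,1]$, the chain $m_0+\partial\lfloor h+y\rfloor$ has entries $\lfloor m_e\rfloor$ or $\lceil m_e\rceil$. So it is a matching of class $a$, and its average over $y$ is $m$. In particular, $M_*$ can be chosen as in the statement of the theorem.

Take a positive central $\theta\in P$ of class $a$. For small $v\in V_0$, the chain $\theta+v$ is then an average of matchings of class $a$. For $\psi\in\mathcal D$, the function $v\mapsto\|W(v)\psi\|$ is log-convex, because
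$$\|W(\tfrac{v+v'}2)\psi\|^2=|\langle W(v)\psi,W(v')\psi\rangle| .$$
Hence $\|W(bv/2)\psi\|^2\le Ch_a(\psi)$ for small $v\in V_0$.

Since $V_0$ maps onto $V/\ker\omega$, the form $h_a$ dominates a positive multiple of $\sum_j(\cosh\epsilon\hat x_j+\cosh\epsilon\hat p_j)$ for some $\epsilon>0$. It therefore dominates a multiple of the harmonic oscillator. By the min-max principle, $H_a$ has compact resolvent. Theorem 1 now gives the joint eigenbasis.

### Part 2: the Baxter equations

**A scalar relation.** Let $\psi$ be a joint eigenvector and put $f(\xi)=\langle\psi,T(\xi)\psi\rangle$. By Proposition 4(2), the matrix elements in (8) equal $h_a(\phi,T(\xi+ba)\psi)$. By Lemma 1 we may let $\phi\to\psi$ in all the form norms at once. This gives
$$\sum_a\sigma(a)E_a\,e^{-i\pi b\,a\wedge\xi}f(\xi+ba)=0\qquad(\xi\in i\mathbb R^2),\tag{12}$$
together with the dual relation.

**Decay.** By (7), $f$ decays exponentially in $\operatorname{Im}\xi$, locally uniformly in $\operatorname{Re}\xi\in\eta\Delta^\circ$. For $v\in\frac\eta2\Delta^\circ$ we have the sharper bound
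$$|f(v+iy)|\le Ce^{-\pi|v\wedge y|-c\|y\|}.\tag{13}$$
To prove it, take $\epsilon>0$ small and positive central $m,m'\in P$ with $[m]=2v/(\eta-\epsilon)$ and $[m']=0$. Use the contour
$$\operatorname{Re}s=\epsilon m'+\tfrac{\eta-\epsilon}2(m+m').$$
By Lemma 2, $D(\operatorname{Re}s,t)\ge c\|t\|+|v\wedge y|$ for every cycle $t$ of class $y$. Now (7) gives (13).

**Nonvanishing.** We need a holomorphic $f\not\equiv0$ with these properties. Deform the given Weyl system through $e^{2\pi\lambda\chi}W_0$, $\lambda\in\mathbb R$, so that $\lambda=1$ is the given one.

The Hamiltonians form self-adjoint holomorphic families of type (B). By the Rellich–Kato theorem [Ka, Theorem VII.3.9 and Remark VII.4.22], $H_0(\lambda)$ has an orthonormal eigenbasis that is real-analytic in $\lambda\in\mathbb R$.

Group the branches that have the same eigenvalue function. Each group is finite and spans a full eigenspace for all but countably many $\lambda$. By Theorem 1 and continuity, its span is invariant under all the other resolvents for every $\lambda$. Repeating the argument for these analytic Hermitian matrices gives an analytic basis of joint eigenvectors.

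Choose a branch $\psi_\lambda$ that has the prescribed joint eigenvalue at $\lambda=1$, and let $f_\lambda$ be the corresponding function. By (7), $f_\lambda(\xi)$ is real-analytic in $\lambda$. At $\lambda=0$ all central vectors act trivially, so Lemma 5 gives $f_0\not\equiv0$. Hence there is a least $k\ge0$ such that
$$f:=\partial_\lambda^kf_\lambda\big|_{\lambda=1}\not\equiv0 .$$
By Leibniz's rule, this $f$ satisfies (12) and its dual at $\lambda=1$. Differentiation only inserts polynomial factors into the integral defining $T$. So $f$ is holomorphic and satisfies the decay bounds above.

**Construction of $Q$.** Define a bounded operator on $L^2(\mathbb R)$ by
$$K=\int_{\mathbb R^2}f(iy)X(-iy)\,dy .$$
It is nonzero, because $f$ cannot vanish identically on $i\mathbb R^2$ and the Weyl transform is injective. In matrix elements between entire vectors, (1) lets us shift the contour to any real part in $\eta\Delta^\circ$.

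First shift to $v\in\frac\eta2\Delta^\circ$. Since $X(v)X(-v-iy)=e^{\pi v\wedge y}X(-iy)$, the bound (13) shows that the range of $K$ lies in $\operatorname{Dom}X(v)$.

Next shift to $ba$, which lies in $\eta\Delta^\circ$ because $0\in\Delta^\circ$. For entire vectors $\phi,\phi'$,
$$\langle X(ba)\phi,K\phi'\rangle=\int_{\mathbb R^2}f(ba+iy)\,e^{-i\pi b\,a\wedge iy}\,\langle\phi,X(-iy)\phi'\rangle\,dy .$$
Choose $\phi'$ with $Q:=K\phi'\ne0$. By (12),
$$\sum_a\sigma(a)E_a\langle X(ba)\phi,Q\rangle=0 .$$
Since $ba/2\in\frac\eta2\Delta^\circ$, the vector $Q$ lies in the form domain of every term. Lemma 1 extends the identity to all $\phi$ in that domain. The dual equation follows in the same way, for the same $Q$.

### Part 3: spider moves

Let $y$ be the counterclockwise boundary of a quadrilateral face. By (6), $\omega(M,y)=1-j$, where $j\in\{0,1,2\}$ is the number of edges of $M$ on this face. The matchings with $j=2$ come in pairs $M,\ M+y$.

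By [GK, §4], the spider move at this face is a cluster mutation that preserves the classical Hamiltonians. Explicitly, there is an $\omega$-preserving identification of the two spaces $V$ under which the substitution
$$\mathsf x^m\mapsto\mathsf x^m(1+\mathsf x^y)^{\omega(m,y)}$$
takes each $\sum_{[M]=a}\mathsf x^M$ to the corresponding sum for the new graph. It splits each monomial with $j=0$ into two, and merges each pair with $j=2$ into one.

Let $\Phi=\Phi^{\hbar}$ be the quantum dilogarithm of [SY], with $\hbar=b^2$. It is unimodular on $\mathbb R$. It is holomorphic and zero-free for $|\operatorname{Im}z|<\pi(1+\hbar)$, and $\Phi^{\pm1}$ grow at most exponentially on closed substrips. Its difference equations give, for real $z$,
$$|\Phi(z\pm i\pi\hbar)|^2=(1+e^z)^{\pm1},\qquad|\Phi(z\pm i\pi)|^2=(1+e^{z/\hbar})^{\pm1}.$$

Put $z=\log W(by)$ and $U=\Phi(z)$. Moving $W(bM/2)$ past a function of $z$ shifts $z$ by $i\pi\hbar\,\omega(M,y)$, which stays inside the strip. Hence, for $\psi\in\mathcal D$,
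$$\|W(bM/2)U\psi\|^2=\big\|(1+e^z)^{\omega(M,y)/2}\,W(bM/2)\psi\big\|^2 .$$
This splits and merges the terms of $h_a$ exactly as in the substitution above. So $h_a(U\psi)=h_a^{\rm new}(\psi)$ on $\mathcal D$. In the same way, $h_a^{\rm new}(U^{-1}\psi)=h_a(\psi)$ on $\mathcal D$. By Lemma 1, $U$ identifies the two closed forms. For the dual forms the shift is $i\pi\omega(M,y)$, and the same argument applies.

A closed sequence of moves that preserves the Casimirs therefore gives a unitary commuting with every $H_a$ and $H_a^\vee$. By Part 1 their joint eigenspaces are finite-dimensional and span the Hilbert space. Diagonalizing the unitary on each of them completes the proof. $\square$
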